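\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newcommand{\BC}{\mathbb C}
\newcommand{\BR}{\mathbb R}
\newcommand{\BH}{\mathbb H}
\newcommand{\BW}{\mathbb W}
\newcommand{\CA}{\mathcal A}
\newcommand{\CN}{\mathcal N}
\newcommand{\CO}{\mathcal O}
\newcommand{\CS}{\mathcal S}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\s}{\mathfrak s}
\newcommand{\fsp}{\mathfrak{sp}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\RO}{\mathrm O}
\newcommand{\RU}{\mathrm U}
\newcommand{\RS}{\mathrm S}
\newcommand{\bP}{\mathbf P}
\newcommand{\bV}{\mathbf V}
\newcommand{\oH}{\operatorname{H}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Hol}{\operatorname{Hol}}
\newcommand{\Ad}{\operatorname{Ad}}
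\newcommand{\ind}{\operatorname{ind}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\hot}{\mathbin{\widehat\otimes}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cort}[thm]{Corollary}
\newtheorem{lemt}[thm]{Lemma}
\newtheorem{prpt}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Comparison and sharp vanishing for theta lifting]{Comparison Theorem and Sharp Vanishing for Homological Theta Lifting}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Theta lifting; Automatic continuity; Schwartz homology; Highest weight modules}
\subjclass[2020]{11F27, 22E46, 22E50}

\begin{abstract}
For every archimedean reductive dual pair and in every degree, we prove that the smooth homological theta lift is the Casselman--Wallach globalization of the algebraic one. In particular, the smooth and algebraic full theta lifts agree. We also determine exactly the degrees in which a homological theta lift can be nonzero, and hence the dual pairs for which theta lifting is exact. Both results rest on a holomorphic Iwasawa decomposition over a bounded symmetric domain.
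\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $(G',H')$ be a reductive dual pair in $\Sp(\BW)$, where $\BW$ is a symplectic space over $\BR$ or $\BC$. Let $G$ and $H$ be the inverse images of $G'$ and $H'$ in the metaplectic double cover, with maximal compact subgroups $K$ and $K_H$. The Weil representation has a smooth form $\Omega$ and an algebraic form $\omega\subseteq\Omega$, the Fock module; see Subsection \ref{Sub:theta} for conventions. For a Harish-Chandra module $\pi$ of $G$, with Casselman--Wallach globalization $\pi^\infty$, there are accordingly two homological theta lifts. Inclusion induces a map between them:
\begin{equation}\label{Eq:comp}
\oH_i(\g,K;\omega\otimes\pi)\longrightarrow \oH_i^{\CS}(G,\Omega\hot\pi^\infty).
\end{equation}

Geng and Xue \cite{GX26} proved that the Schwartz homology on the right is a Casselman--Wallach representation of $H$, which is zero for $i>\dim G/K$. This leaves two questions: which representation is it, and what is the true vanishing range? We answer both for all dual pairs.

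\begin{thm}\label{ThmA}
For every Harish-Chandra module $\pi$ of $G$ and every $i\geq0$, the map \eqref{Eq:comp} is an isomorphism onto the space of $K_H$-finite vectors. Thus
\[
\oH_i^{\CS}(G,\Omega\hot\pi^\infty)\cong\oH_i(\g,K;\omega\otimes\pi)^\infty .
\]
\end{thm}

To state the second result, put $\binom x2:=0$ for $x\leq1$, and define
\[
\alpha(n,m):=\binom{n+1-\lceil m/2\rceil}{2},\qquad \gamma(n,m):=\binom{n-m}{2},
\]
\[
\beta(p,q,m)=\beta(q,p,m):=
\begin{cases}
q(p-m)& m\leq p-q,\\
\lfloor (p+q-m)^2/4\rfloor& p-q\leq m\leq p+q,\\
0& m\geq p+q,
\end{cases}
\qquad (p\geq q).
\]
For an irreducible dual pair, define $d(G,H)$ by Table \ref{Tab}. For a general dual pair, take the sum over its irreducible factors.

\begin{table}[ht]
\centering\small
\begin{tabular}{c c|c|c|c}
$G'$&$H'$&$M'$&$d(G,H)$&$d(G,H)=0$\\ \hline
$\Sp(2n,\BR)$&$\RO(r,s)$&$\Sp(2n,\BR)^2$&$\alpha(n,r)+\alpha(n,s)$&$r,s\geq2n-1$\\
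$\RO(p,q)$&$\Sp(2m,\BR)$&$\RU(p,q)$&$\beta(p,q,m)$&$m\geq p+q-1$\\
$\RU(p,q)$&$\RU(r,s)$&$\RU(p,q)^2$&$\beta(p,q,r)+\beta(p,q,s)$&$r,s\geq p+q-1$\\
$\RO^*(2n)$&$\Sp(r,s)$&$\RO^*(2n)^2$&$\gamma(n,r)+\gamma(n,s)$&$r,s\geq n-1$\\
$\Sp(p,q)$&$\RO^*(2m)$&$\RU(2p,2q)$&$\beta(2p,2q,m)$&$m\geq2p+2q-1$\\
$\Sp(2n,\BC)$&$\RO(m,\BC)$&$\Sp(4n,\BR)$&$\alpha(2n,m)$&$m\geq4n-1$\\
$\RO(n,\BC)$&$\Sp(2m,\BC)$&$\RO^*(2n)$&$\gamma(n,m)$&$m\geq n-1$\\ \hline
$\GL(n,\BR)$&$\GL(m,\BR)$&$\Sp(2n,\BR)$&$\alpha(n,m)$&$m\geq2n-1$\\
$\GL(n,\BC)$&$\GL(m,\BC)$&$\RU(n,n)$&$\beta(n,n,m)$&$m\geq2n-1$\\
$\GL(n,\BH)$&$\GL(m,\BH)$&$\RO^*(4n)$&$\gamma(2n,m)$&$m\geq2n-1$
\end{tabular}
\medskip
\caption{Irreducible dual pairs. The last column assumes that $G$ is noncompact; if $G$ is compact, then $d(G,H)=0$.}\label{Tab}
\end{table}

\begin{thm}\label{ThmB}
There is an irreducible Harish-Chandra module $\pi$ of $G$ with
\[
\oH_i^{\CS}(G,\Omega\hot\pi^\infty)\neq0
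\]
if and only if $0\leq i\leq d(G,H)$. For $i>d(G,H)$ this space vanishes for every Harish-Chandra module $\pi$. The functor $\pi^\infty\mapsto(\Omega\hot\pi^\infty)_G$ is exact if and only if $d(G,H)=0$.
\end{thm}

For $(\GL(n,\BC),\GL(n,\BC))$, for example, the bound $n^2$ of \cite{GX26} becomes $\lfloor n^2/4\rfloor$, and this value is attained.

For irreducible $\pi$, Howe's algebraic full theta lift is $\Theta(\pi)=(\omega\otimes\pi^\vee)_{\g,K}$. The smooth full theta lift $\Theta(\pi^\infty)$ is the maximal Hausdorff quotient of $(\Omega\hot(\pi^\vee)^\infty)_G$. In degree zero, Theorem \ref{ThmA} gives the following automatic continuity statement.

\begin{cort}\label{Cor}
For every irreducible $\pi$ we have $\Theta(\pi^\infty)\cong\Theta(\pi)^\infty$. For arbitrary Harish-Chandra modules $\pi$ of $G$ and $\rho$ of $H$, every $(\g\times\h,K\times K_H)$-invariant functional on $\omega\otimes\pi\otimes\rho$ extends continuously to $\Omega\hot\pi^\infty\hot\rho^\infty$.
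\end{cort}

The problem of comparing the two theories goes back to their construction by Howe \cite{How89b}. Bao and Sun \cite{BS17} showed that the two correspondences of irreducible representations agree when there is no quaternionic Type I factor. Corollary \ref{Cor} removes this restriction and treats the full lifts. Homological theta lifting was introduced over $p$-adic fields in \cite{APS17}.

The work closest to ours is that of Geng and Wu \cite{GW26} on archimedean Type II pairs. Among other results, they compare the two full theta lifts of standard modules, and they show that the higher homology vanishes identically if and only if $m\geq2n-1$. The latter result is the last column of the last three rows of Table \ref{Tab}; its $p$-adic counterpart is in \cite{CLLTZ25}. For Type I pairs, the algebraic theory in the stable range is studied in \cite{LM15,Lan17}. A comparison theorem for the homology of nilradicals, which we do not need, is proved in \cite{XY26}.

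Here is an outline of the proofs. Each $K_H$-isotypic part of $\omega$ is a multiple of a highest weight module for a Hermitian group $M\supseteq G$, a double cover of the group $M'$ in Table \ref{Tab}. Let $\CO$ be the category of Harish-Chandra modules of $M$ of highest weight type, defined in Subsection \ref{Sub:theta}. We deduce Theorem \ref{ThmA} from the following result.

\begin{thm}\label{ThmC}
For every $L\in\CO$, every Harish-Chandra module $\pi$ of $G$ and every $i\geq0$, the natural map
\[
\oH_i(\g,K;L\otimes\pi)\longrightarrow\oH_i^{\CS}(G,L^\infty\hot\pi^\infty)
\]
is an isomorphism of finite-dimensional spaces.
\end{thm}

In Section \ref{Sec:red} we reduce this to computing the homology of a globalized generalized Verma module with respect to the Iwasawa subalgebra $\s=\mathfrak a\oplus\n$ of $\g$. The dual of such a module consists of holomorphic functions of moderate growth on the bounded domain $D$ of $M$. The main point is that $\s$ gives a holomorphic frame at every point of $D$. The dual complex is therefore a de Rham complex, and in Section \ref{Sec:Verma} we compute it by the Poincar\'e lemma. In Section \ref{Sec:van} we compare this frame with the constant frame. This identifies the top nonvanishing degree with that of the Koszul complex of a null cone, and leads to Theorem \ref{ThmB}.

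\section{Preliminaries and Background}

Gothic letters denote complexified Lie algebras. We write $\RU(\cdot)$ and $\RS(\cdot)$ for their enveloping and symmetric algebras, and $\hot$ for the completed projective tensor product.

\subsection{Casselman--Wallach representations}
A Harish-Chandra module is a finitely generated admissible $(\g,K)$-module; it has finite length. An \emph{SF-representation} is a smooth Fr\'echet representation of moderate growth. We use the Casselman--Wallach theorem, for any real reductive group, in the following form.

\begin{lemt}[{\cite[Chapter 11]{Wal92}, \cite{BK14}}]\label{Lem:CW}
A Harish-Chandra module $\pi$ is the space of $K$-finite vectors of a unique SF-representation $\pi^\infty$. The space $\pi^\infty$ is nuclear, and the functor $\pi\mapsto\pi^\infty$ is exact. A $(\g,K)$-map from $\pi$ to an SF-representation extends continuously to $\pi^\infty$. An invariant pairing of two Harish-Chandra modules extends continuously to their globalizations.
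\end{lemt}

Write $\g=\fk\oplus\p$ for the Cartan decomposition and $G=KAN$ for an Iwasawa decomposition. Put
\[
\s:=\mathfrak a\oplus\n,\qquad K_0:=Z_K(A),\qquad P_{\min}:=K_0AN .
\]
A \emph{principal series} is the Harish-Chandra module of the unnormalized smooth induction $\ind_{P_{\min}}^G\xi$, where $\xi$ is an irreducible finite-dimensional representation of $P_{\min}/N$. By Casselman's theorem \cite[Section 3.8]{Wal88}, each irreducible Harish-Chandra module embeds in a principal series.

\subsection{Theta correspondence}\label{Sub:theta}
We regard a complex symplectic space as a real one by taking the real part of its form. In \cite{GX26} the groups act through a splitting of the $\BC^1$-metaplectic cover. On a common finite cover, that action and ours differ by a character, so our results hold in either convention.

Choose a positive compatible complex structure $J$ on $\BW$ which induces Cartan involutions of $G'$ and $H'$. Write $K_H'$ for the image of $K_H$ in $H'$. The Fock module is a polynomial ring $\omega=\BC[X]$, and it is the space of vectors in $\Omega$ which are finite under $J\in\fsp$. In the decomposition
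\[
\fsp=\fsp^{(2,0)}\oplus\fsp^{(1,1)}\oplus\fsp^{(0,2)},
\]
the first summand acts by multiplication by quadratic forms, the second preserves degrees, and the third lowers degrees by two.

Let $M'$ be the product, over the irreducible factors of the dual pair, of the groups in the third column of Table \ref{Tab}. It is connected and contains $G'$. The inclusion of $G'$ extends to a homomorphism $\iota:M'\to\Sp(\BW)$ whose image is the centralizer of $K_H'$. Let $M\supseteq G$ be the pullback of the metaplectic cover along $\iota$, with maximal compact subgroup $K_M\supseteq K$. We recall the following standard facts \cite{How89a}, \cite[Section 3]{How89b}.

\begin{itemize}
\item[(M1)] In the Harish-Chandra decomposition $\m=\p^+\oplus\fk_M\oplus\p^-$, the three summands map into $\fsp^{(2,0)}$, $\fsp^{(1,1)}$ and $\fsp^{(0,2)}$, respectively.
\item[(M2)] $G'$ is the fixed group of an involution $\sigma$ of $M'$. Its complexified differential preserves $\fk_M$ and exchanges $\p^+$ with $\p^-$.
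\item[(M3)] For each irreducible representation $\tau$ of $K_H$, the $(\m,K_M)$-module $\omega_\tau:=\Hom_{K_H}(\tau,\omega)$ is irreducible or zero.
\end{itemize}

When $M'=G'\times G'$, the involution exchanges the factors, and the factors carry opposite complex structures. If $r$ or $s$ is zero, then $\iota$ is trivial on one factor. We keep that factor, so that (M2) holds for compact $H$ as well.

Put $\q:=\fk_M\oplus\p^-$. By (M2), the map $Y\mapsto Y+\sigma Y$ is a $K$-isomorphism $\p^+\to\p$. Hence
\begin{equation}\label{Eq:gq}
\m=\g+\q,\qquad\g\cap\q=\fk,\qquad\dim\s=\dim\p^+ .
\end{equation}

Let $\CO$ be the category of Harish-Chandra modules of $M$ on which $\p^-$ acts locally nilpotently. For an irreducible representation $E$ of $K_M$, extended trivially to $\p^-$, it contains the generalized Verma module
\[
\bV(E):=\RU(\m)\otimes_{\RU(\q)}E .
\]
Every irreducible object of $\CO$ is a quotient of some $\bV(E)$. For a locally finite $K$-module $F$, put $\bP(F):=\RU(\g)\otimes_{\RU(\fk)}F$. This is a projective $(\g,K)$-module, and it is free over $\RU(\s)$. By \eqref{Eq:gq} and the Poincar\'e--Birkhoff--Witt theorem,
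\begin{equation}\label{Eq:VP}
\bV(E)\cong\bP(E)\quad\text{as $(\g,K)$-modules.}
\end{equation}

\begin{lemt}\label{Lem:tau}
The module $\omega_\tau$ belongs to $\CO$, and $\Hom_{K_H}(\tau,\Omega)=(\omega_\tau)^\infty$.
\end{lemt}

\begin{proof}
The first claim follows from (M1) and (M3). The space $\Hom_{K_H}(\tau,\Omega)$ is an SF-representation of $M$. Since $J$ commutes with $K'_H$, it lies in the image of $\fk_M$. So the space of $K_M$-finite vectors is $\omega_\tau$, and Lemma \ref{Lem:CW} applies.
\end{proof}

\section{Schwartz homology and reduction to Verma modules}\label{Sec:red}

\subsection{Schwartz homology}
If $V$ is a $(\g,K)$-module or an SF-representation of $G$, let
\[
C_\bullet(V):=(\wedge^\bullet(\g/\fk)\otimes V)^K
\]
be the standard complex for $\oH_*(\g,K;V)$. Here we identify invariants and coinvariants of compact groups. For a $(\g,K)$-module $\Pi$, the module $\bP(F)\otimes\Pi\cong\bP(F\otimes\Pi)$ is projective. Therefore
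\begin{equation}\label{Eq:acyclic}
\oH_0(\g,K;\bP(F)\otimes\Pi)=(F\otimes\Pi)^K,\qquad \oH_i(\g,K;\bP(F)\otimes\Pi)=0\quad(i>0).
\end{equation}

We need three results of Chen and Sun \cite[Theorems 7.7 and 7.5, Proposition 1.9]{CS21}. First, the Schwartz homology of an SF-representation of an almost linear Nash group is its Lie algebra homology relative to a maximal compact subgroup. Thus $\oH^{\CS}_i(G,V)=\oH_i(C_\bullet(V))$. Second, Shapiro's lemma holds. For $V$ an SF-representation of $G$, these two results give
\begin{equation}\label{Eq:Shapiro}
\oH_i^{\CS}(G,V\hot\ind_{P_{\min}}^G\xi)\cong\oH_i^{\CS}(P_{\min},V\otimes\xi\otimes\delta^{-1})\cong\oH_i(\s,V\otimes\xi\otimes\delta^{-1})^{K_0},
\end{equation}
where $\delta$ is the modular character of $P_{\min}$. Third, finite-dimensional Schwartz homology is Hausdorff.

We also use the main theorem of Geng and Xue.

\begin{thm}[{\cite[Theorem 1.1]{GX26}}]\label{Thm:GX}
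For every Harish-Chandra module $\pi$ of $G$ and every $i$, the space $\oH_i^{\CS}(G,\Omega\hot\pi^\infty)$ is a Casselman--Wallach representation of $H$.
\end{thm}

\subsection{Reduction step}
The following proposition is proved in Section \ref{Sec:Verma}. Here we derive Theorems \ref{ThmC} and \ref{ThmA} from it.

\begin{prpt}\label{Prop:key}
Let $E$ be an irreducible representation of $K_M$, and let $\nu$ be a character of $\s$ trivial on $\n$. Then $\oH_i(\s,\bV(E)^\infty\otimes\BC_\nu)=0$ for $i>0$, and the natural map $E\to\oH_0(\s,\bV(E)^\infty\otimes\BC_\nu)$ is bijective.
\end{prpt}

\begin{proof}[Proof of Theorem \ref{ThmC}]
Let $Z_i(L,\pi)$ be the $i$-th homology of the complex of vector spaces
\[
C_\bullet(L^\infty\hot\pi^\infty)/C_\bullet(L\otimes\pi).
\]
The comparison maps are all bijective if and only if all $Z_i(L,\pi)$ vanish. Globalization is exact, and so is $\hot$ on nuclear Fr\'echet spaces. Hence a short exact sequence in either variable gives a long exact sequence for $Z_*$.

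\emph{Step 1: $L=\bV(E)$ and $\pi^\infty=\ind_{P_{\min}}^G\xi$.} The algebra $\s$ acts on $\xi\otimes\delta^{-1}$ through a character. By \eqref{Eq:Shapiro} and Proposition \ref{Prop:key}, the Schwartz homology is $(E\otimes\xi)^{K_0}$, placed in degree zero. By \eqref{Eq:VP} and \eqref{Eq:acyclic}, the algebraic homology is $(E\otimes\pi)^K\cong(E\otimes\xi)^{K_0}$, also in degree zero. The comparison map in degree zero has dense image, because $L\otimes\pi$ is dense in $L^\infty\hot\pi^\infty$. Its target is finite-dimensional and Hausdorff. So it is surjective, and it is bijective since the dimensions agree.

\emph{Step 2: $L=\bV(E)$ and $\pi$ is arbitrary.} We use the usual descending induction on $i$, as in \cite{AGKL16,GX26}. The groups $Z_i$ vanish for $i>\dim\p$. Suppose that $Z_{i+1}(L,-)=0$. Embed an irreducible $\pi$ in a principal series $I$. The outer terms of the exact sequence
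\[
Z_{i+1}(L,I/\pi)\to Z_i(L,\pi)\to Z_i(L,I)
\]
vanish, so $Z_i(L,\pi)=0$. Induction on the length gives $Z_i(L,-)=0$.

\emph{Step 3: $L$ and $\pi$ are arbitrary.} Now we use ascending induction, starting from $Z_{-1}=0$. Suppose that $Z_{i-1}(-,\pi)=0$ on $\CO$. Write an irreducible $L$ as $\bV(E)/L_1$. The exact sequence
\[
Z_i(\bV(E),\pi)\to Z_i(L,\pi)\to Z_{i-1}(L_1,\pi)
\]
gives $Z_i(L,\pi)=0$, and again we pass to all $L$ by induction on the length.

Finally, $\oH_i(\g,K;\bV(E)\otimes\pi)$ is finite-dimensional by \eqref{Eq:acyclic}. The induction of Step 3, applied to $\oH_i(\g,K;-\otimes\pi)$, extends this to all $L\in\CO$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmA}]
The projector onto a $K_H$-type $\tau$ acts on both complexes and commutes with the differentials. By Lemma \ref{Lem:tau}, the $\tau$-isotypic part of \eqref{Eq:comp} is the identity of $\tau$ tensored with the map
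\[
\oH_i(\g,K;\omega_\tau\otimes\pi)\to\oH_i^{\CS}(G,(\omega_\tau)^\infty\hot\pi^\infty).
\]
This map is bijective by Theorem \ref{ThmC}. Summing over $\tau$, we conclude by Theorem \ref{Thm:GX} and Lemma \ref{Lem:CW}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor}]
The first claim is the case $i=0$ of Theorem \ref{ThmA}, applied to $\pi^\vee$. An invariant functional as in the second claim is an invariant pairing between $\oH_0(\g,K;\omega\otimes\pi)$ and $\rho$. By Lemma \ref{Lem:CW} and Theorem \ref{ThmA}, it extends to a continuous pairing between $(\Omega\hot\pi^\infty)_G$ and $\rho^\infty$.
\end{proof}

\begin{rmk}
Theorem \ref{Thm:GX} is stated in \cite{GX26} for all dual pairs, with the notational changes for odd orthogonal factors left to the reader. We use it only in the last sentence of the proof of Theorem \ref{ThmA}. The isotypic parts occurring in that proof are finite-dimensional, hence Hausdorff. So, independently of \cite{GX26}, the algebraic homology is the space of $K_H$-finite vectors in the maximal Hausdorff quotient of the Schwartz homology. In particular, the isomorphism $\Theta(\pi^\infty)\cong\Theta(\pi)^\infty$ and the nonvanishing in Theorem \ref{ThmB} do not depend on \cite{GX26}.
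\end{rmk}

\section{Generalized Verma modules}\label{Sec:Verma}

This section proves Proposition \ref{Prop:key}. We first fix some notation. Let $M_\BC$ be the complexification of $M'$, and let $Q\subseteq M_\BC$ be the parabolic subgroup with Lie algebra $\q$. The complexification $K_{M,\BC}$ of $K_M$ is a double cover of the Levi factor of $Q$. We regard $\p^+$ as an open subset of $M_\BC/Q$ by $z\mapsto\exp(z)Q$. Then
\[
D:=M'Q/Q\cong M/K_M
\]
is a product of matrix balls in $\p^+$. Thus it is the open unit ball of a semialgebraic norm $\|\cdot\|$. Let $S_\BC\subseteq M_\BC$ be the connected algebraic subgroup with Lie algebra $\s$.

\subsection{Holomorphic Iwasawa decomposition}
The next two lemmas are a form of the holomorphic extension of the Iwasawa decomposition due to Kr\"otz and Stanton \cite{KS04,KS05}. We give a direct proof in our setting.

\begin{lemt}\label{Lem:frame}
For every $m\in M'$ we have $\s\cap\Ad(m)\q=0$. Hence a basis of $\s$ gives a frame of the holomorphic tangent bundle of $D$.
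\end{lemt}

\begin{proof}
By (M1), $\q$ preserves one eigenspace $\ell$ of $J$ in $\BW_\BC:=\BW\otimes_\BR\BC$, and $\fk_M\oplus\p^+$ preserves the other eigenspace $\bar\ell$. Both are Lagrangian. Choose the sign in the Hermitian form $h(u,v)=\pm\sqrt{-1}\langle u,\bar v\rangle$ so that $h$ is positive definite on $\ell$ and negative definite on $\bar\ell$.

Let $Y\in\s\cap\Ad(m)\q$. Since $Y=\sigma Y$, it also lies in $\Ad(\sigma m)(\fk_M\oplus\p^+)$. So $Y$ preserves the Lagrangians
\[
\ell_+:=\iota(m)\ell,\qquad\ell_-:=\iota(\sigma m)\bar\ell .
\]
The form $h$ is positive definite on $\ell_+$ and negative definite on $\ell_-$, whence $\BW_\BC=\ell_+\oplus\ell_-$. Write $u=u_++u_-$ accordingly, and set
\[
b(u,v):=\langle u_+-u_-,v\rangle=\langle u_+,v_-\rangle+\langle v_+,u_-\rangle .
\]
This is a symmetric bilinear form for which $Y$ is skew. For $u\neq0$,
\[
\operatorname{Re}h(u_+-u_-,u)=h(u_+,u_+)-h(u_-,u_-)>0,
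\]
so $b(u,\bar u)\neq0$. Therefore $b$ is nondegenerate on every subspace stable under complex conjugation.

The group $AN$ preserves a complete flag in the real space $\BW$. Let $(F_j)$ be the complexified flag, which $Y$ preserves. The lines $F_j\cap F_{j-1}^{\perp_b}$ are $Y$-stable and nondegenerate for $b$, and they span $\BW_\BC$. A skew operator on a nondegenerate line is zero. Thus $Y$ acts trivially on $\BW_\BC$, and $Y=0$ because $Y\in\g$. The last assertion follows from \eqref{Eq:gq}.
\end{proof}

\begin{lemt}\label{Lem:s}
There is a holomorphic semialgebraic map $s:D\to S_\BC$ with $s(0)=1$ and $s(z)Q=\exp(z)Q$. It is locally biholomorphic, and for each $z\in D$ we have $s(gz)=gs(z)$ for $g\in S_\BC$ near $1$.
\end{lemt}

\begin{proof}
By Lemma \ref{Lem:frame}, each point of $D$ has an open $S_\BC$-orbit and a finite stabilizer. The irreducible variety $M_\BC/Q$ has at most one open orbit. Hence the semialgebraic set
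\[
\{(z,g)\in D\times S_\BC:\exp(-z)g\in Q\}
\]
is a finite unramified holomorphic covering of $D$. As $D$ is convex, the component through $(0,1)$ is the graph of a holomorphic map $s$. Components of semialgebraic sets are semialgebraic. The remaining claims hold because $s$ is locally inverse to the orbit map.
\end{proof}

\subsection{Holomorphic functions of moderate growth}
Call a function on $D$ or on $M'$ \emph{moderate} if it is bounded by a continuous semialgebraic function. On $M$ we use the bounds pulled back from $M'$. By \cite[Proposition 2.6.2]{BCR98}, this means a bound $c(1-\|z\|)^{-k}$ on $D$, and moderate growth in the usual sense on $M$. The map $M'\to D$ is semialgebraic and has a continuous semialgebraic section, given by the polar decomposition. So a function on $D$ is moderate if and only if its pullback to $M$ is moderate.

Let $\CA$ be the algebra of moderate holomorphic functions on $D$. By Cauchy's estimates it is stable under differentiation. The algebra $\m$ acts on $\CA$ by left translation, through polynomial vector fields.

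\begin{lemt}\label{Lem:Poincare}
We have $\oH^0(\s,\CA)=\BC$ and $\oH^j(\s,\CA)=0$ for $j>0$.
\end{lemt}

\begin{proof}
The determinant of the frame in Lemma \ref{Lem:frame} is a polynomial without zeros on $D$, hence a unit of $\CA$. Evaluation on the frame therefore identifies the de Rham complex $\CA\otimes\wedge^\bullet(\p^+)^*$ with the cochain complex $\Hom(\wedge^\bullet\s,\CA)$. On forms of degree $j\geq1$, the radial homotopy of the Poincar\'e lemma is built from multiplication by coordinates and from the operator
\[
f(z)\longmapsto\int_0^1t^{j-1}f(tz)\,dt .
\]
This operator preserves a bound $c(1-\|z\|)^{-k}$. So the homotopy acts on forms with coefficients in $\CA$.
\end{proof}

\begin{lemt}\label{Lem:unit}
For each character $\nu$ of $\s$ trivial on $\n$, there is a unit $u_\nu\in\CA$ with $u_\nu(0)=1$ and $Yu_\nu=-\nu(Y)u_\nu$ for all $Y\in\s$.
\end{lemt}

\begin{proof}
Write $\nu=\sum c_j\,d\chi_j$, with $c_j\in\BC$ and algebraic characters $\chi_j$ of $S_\BC$. The functions $a_j:=\chi_j\circ s$ are holomorphic, semialgebraic and nowhere zero. Put $u_\nu:=\exp(\sum c_j\log a_j)$, where $\log a_j(0)=0$. The differential equation follows from Lemma \ref{Lem:s}.

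The functions $|a_j|^{\pm1}$ are moderate, so it remains to bound $\operatorname{Im}\log a_j$. The semialgebraic sets $\{a_j\notin\BR_{>0}\}$ and $\{a_j\notin\BR_{<0}\}$ cover $D$, and each has finitely many components. On each component, $\operatorname{Im}\log a_j$ stays in an interval of length $2\pi$. Hence $u_\nu^{\pm1}\in\CA$.
\end{proof}

Let $E$ be an irreducible representation of $K_M$, and write $R$ for right differentiation. Let $\CA(E)$ be the space of moderate smooth functions $F:M\to E^*$ such that
\[
F(mk)=k^{-1}F(m)\quad(k\in K_M),\qquad R(\p^-)F=0 .
\]
The group $M$ acts on $\CA(E)$ by left translation. For trivial $E$ the second condition is the Cauchy--Riemann equation on $D$, so $\CA(\BC)=\CA$.

\begin{lemt}\label{Lem:triv}
There is a smooth map $\Phi:M\to\GL(E^*)$ with $\Phi(1)=1$ such that $f\mapsto\Phi f$ is an isomorphism of $\s$-modules $\CA\otimes E^*\to\CA(E)$. Here $\s$ acts trivially on $E^*$.
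\end{lemt}

\begin{proof}
For $g$ in the open subset $M'Q$ of $M_\BC$, let $\kappa(g)$ be the Levi component of $s(gQ)^{-1}g\in Q$. The map $\kappa$ is holomorphic and semialgebraic. It is right invariant under $\exp\p^-$, right equivariant under the Levi factor, and locally left invariant under $S_\BC$.

Since $M$ is the product of $K_M$ and a contractible space, $\kappa|_{M'}$ has a unique continuous lift $\tilde\kappa:M\to K_{M,\BC}$ which is the identity on $K_M$. It satisfies $\tilde\kappa(mk)=\tilde\kappa(m)k$. Let $\Phi(m)$ be the action of $\tilde\kappa(m)^{-1}$ on $E^*$. Then $\Phi(mk)=k^{-1}\Phi(m)$, and $\Phi$ is killed by $\p^-$ on the right and by $\s$ on the left.

The maps $\Phi^{\pm1}\otimes\Phi^{\pm1}$ descend to continuous semialgebraic maps on $M'$, so $\Phi^{\pm1}$ are moderate. Thus $F\in\CA(E)$ if and only if $\Phi^{-1}F\in\CA\otimes E^*$.
\end{proof}

For holomorphic discrete series, descriptions of the following kind are classical; see for instance \cite{CF04}.

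\begin{lemt}\label{Lem:dual}
The formula $F_\lambda(m)(e):=\lambda(me)$ defines an $M$-isomorphism $\lambda\mapsto F_\lambda$ from the continuous dual of $\bV(E)^\infty$ onto $\CA(E)$.
\end{lemt}

\begin{proof}
The function $F_\lambda$ lies in $\CA(E)$, since $\bV(E)^\infty$ has moderate growth and $\p^-E=0$. The map is injective, since $\RU(\m)E$ is dense.

Fix a compact neighbourhood $C$ of $1$ in $M$. By Lemma \ref{Lem:triv} and Cauchy's estimates, for each $u\in\RU(\m)$ there is a constant $c_u$ such that $|R(u)F(1)|\leq c_u\sup_C|F|$ for all $F\in\CA(E)$. Applying this to left translates, we obtain
\[
|R(u)F(m)|\leq c_u\sup\nolimits_{mC}|F| .
\]
So for a given $F\in\CA(E)$, there is one exponent $k$ such that all the functions $F(\cdot)(e)$ lie in
\[
\{\phi\in C^\infty(M):\ \sup\nolimits_m\|m\|^{-k}|R(u)\phi(m)|<\infty\ \text{ for all }u\in\RU(\m)\},
\]
where $\|m\|$ is an algebraic norm on $M$. This space is an SF-representation under right translation. The map $e\mapsto F(\cdot)(e)$ is $(\q,K_M)$-equivariant, so it extends to $\bV(E)$. By Lemma \ref{Lem:CW} it extends continuously to $\bV(E)^\infty$. Composing with evaluation at $1$ gives a functional $\lambda$ with $F_\lambda=F$.
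\end{proof}

\subsection{Proof of Proposition \ref{Prop:key}}
Consider the complex of Fr\'echet spaces $\wedge^\bullet\s\otimes\bV(E)^\infty\otimes\BC_\nu$. By Lemma \ref{Lem:dual}, its continuous dual is $\Hom(\wedge^\bullet\s,\CA(E)\otimes\BC_{-\nu})$. By Lemmas \ref{Lem:unit} and \ref{Lem:triv}, the map $F\mapsto u_\nu\Phi^{-1}F$ is an isomorphism of $\s$-modules
\[
\CA(E)\otimes\BC_{-\nu}\cong\CA\otimes E^*,
\]
and it preserves the value at the base point. Lemma \ref{Lem:Poincare} now shows that the dual complex is exact in positive degrees. It also shows that $\lambda\mapsto\lambda|_E=F_\lambda(1)$ identifies the zeroth cohomology with $E^*$.

In particular, the image of each transposed differential is the kernel of the next one, so it is weak-$*$ closed. By the closed range theorem for Fr\'echet spaces \cite[IV.7.7]{Sch71}, the original differentials have closed images. The homology groups are therefore Fr\'echet spaces. By the Hahn--Banach theorem, their duals are the cohomology groups just computed. Hence $\oH_i=0$ for $i>0$, and $E\to\oH_0$ is bijective because its transpose is. \qed

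\section{The vanishing range}\label{Sec:van}

In this section we prove Theorem \ref{ThmB}. Fix $\tau$ with $L:=\omega_\tau\neq0$. This is a graded $\RS(\p^+)$-module, which is finitely generated because it is a quotient of some $\bV(E)$. Put
\[
E_i:=\oH_i(\p^+,L)=\operatorname{Tor}_i^{\RS(\p^+)}(L,\BC),\qquad e=e(\tau):=\max\{i:E_i\neq0\}.
\]
The $E_i$ are finite-dimensional graded $K$-modules, and $e$ is the projective dimension of $L$ over $\RS(\p^+)$. For an arbitrary $(\g,K)$-module $\Pi$, write
\[
T_i(\Pi):=\oH_i(\g,K;L\otimes\Pi).
\]

\subsection{A finite projective resolution}

\begin{lemt}\label{Lem:res}
There is an exact sequence of $(\g,K)$-modules
\begin{equation}\label{Eq:res}
0\to\bP(E_e)\to\cdots\to\bP(E_0)\to L\to0 .
\end{equation}
Hence $T_*(\Pi)$ is the homology of a complex $(E_\bullet\otimes\Pi)^K$ which is functorial in $\Pi$. In particular, $T_i=0$ for $i>e$.
\end{lemt}

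\begin{proof}
Consider $(\g,K)$-modules $V$ with an exhaustive increasing $K$-stable filtration, zero in negative degrees, such that $\p V_j\subseteq V_{j+2}$. Then $\gr V$ is a graded $K$-equivariant $\RS(\p)$-module. If $F$ is a finite-dimensional $K$-module graded in nonnegative degrees, then $\bP(F)$ has such a filtration, with $\gr\bP(F)=\RS(\p)\otimes F$.

Suppose that $\gr V$ is finitely generated, and put $F:=\gr V/\p\gr V$. Lift $F$ to $V$, compatibly with $K$ and with degrees. This gives a filtered map $\bP(F)\to V$ which is surjective on associated graded modules. It is therefore surjective on each step of the filtration. Consequently, the associated graded module of its kernel is the kernel of $\RS(\p)\otimes F\to\gr V$, and we may repeat the construction with the kernel. We obtain a resolution of $V$ whose associated graded complex is the minimal free resolution of $\gr V$.

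Apply this to $L$, filtered by degree. For $Y\in\p^+$, the element $Y+\sigma Y\in\p$ acts on $\gr L=L$ as $Y$ does, by (M1) and (M2). So the terms of the minimal resolution are $\RS(\p)\otimes E_i$, which proves \eqref{Eq:res}. The other claims follow from \eqref{Eq:acyclic}.
\end{proof}

\subsection{Nonvanishing}
A filtered module can have smaller projective dimension than its associated graded module. To rule this out for $L$, we return to the domain $D$.

\begin{lemt}\label{Lem:gauge}
There is an $\s$-module $B$ with $\oH_e(\s,L\otimes B)\neq0$.
\end{lemt}

\begin{proof}
Let $\Lambda^\bullet$ be the space of holomorphic forms on $D$, so that $\Lambda^0=\Hol(D)$. By the Maurer--Cartan equation, a holomorphic map $g:D\to M_\BC$ defines a differential
\[
\nabla_g:=d+g^{-1}dg
\]
on the algebraic tensor product $\Lambda^\bullet\otimes L$.

Take first $g=s$. Pulling back left invariant vector fields from $S_\BC$ makes $\Hol(D)$ into an $\s$-module $B_0$. Then $(\Lambda^\bullet\otimes L,\nabla_s)$ is the cochain complex of $\s$ with coefficients in $L\otimes B_0$. Take next $g=\exp$. In the same way we get the cochain complex of $\p^+$ with coefficients in $L\otimes\Hol(D)$, where $\p^+$ acts on $\Hol(D)$ by constant vector fields.

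These two complexes are isomorphic. Indeed, the map $q(z):=s(z)^{-1}\exp(z)$ takes values in $Q$. Since $D$ is simply connected, it lifts to the double cover $K_{M,\BC}\ltimes\exp\p^-$ of $Q$. This group acts on $L$ locally finitely and compatibly with $\m$. So $q$ defines an automorphism of $\Lambda^\bullet\otimes L$, and $q^{-1}\nabla_sq=\nabla_{sq}=\nabla_{\exp}$.

Put $B:=B_0\otimes\wedge^{\mathrm{top}}\s^*$. Since $\dim\s=\dim\p^+$, Poincar\'e duality for Lie algebras gives
\[
\oH_e(\s,L\otimes B)\cong\oH_e(\p^+,L\otimes\Hol(D)).
\]
The functor $\oH_e(\p^+,L\otimes-)$ is left exact, because $L$ has projective dimension $e$. The inclusion of the constants in $\Hol(D)$ therefore embeds $E_e\neq0$ in the right-hand side.
\end{proof}

\begin{lemt}\label{Lem:top}
There is an irreducible Harish-Chandra module $\pi$ with $T_e(\pi)\neq0$.
\end{lemt}

\begin{proof}
We have $(E_i\otimes\Pi)^K=\Hom_{\g,K}(\bP(E_i^*),\Pi)$. By Yoneda's lemma, the top differential of the complex in Lemma \ref{Lem:res} comes from a map $\bP(E_{e-1}^*)\to\bP(E_e^*)$, where $E_{-1}:=0$. Its cokernel $V$ is finitely generated, and
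\[
T_e(\Pi)=\Hom_{\g,K}(V,\Pi)
\]
for every $(\g,K)$-module $\Pi$.

We claim that $V\neq0$. Let $\mathcal H$ be the Hecke algebra of $(\g,K)$ \cite[Chapter I]{KV95}. It carries commuting left and right $(\g,K)$-module structures, and $(P\otimes\mathcal H)_{\g,K}\cong P$ naturally in the $(\g,K)$-module $P$. With $B$ as in Lemma \ref{Lem:gauge}, use the right structure to form $\Pi:=(\mathcal H\otimes B)_\s$. Then $(P\otimes\Pi)_{\g,K}\cong(P\otimes B)_\s$. Since \eqref{Eq:res} is also a free resolution over $\RU(\s)$, it follows that
\[
T_e(\Pi)\cong\oH_e(\s,L\otimes B)\neq0 .
\]
This proves the claim.

Being finitely generated, $V$ has an irreducible quotient $\pi$, and $T_e(\pi)\neq0$. Irreducible $(\g,K)$-modules are admissible \cite[Section 3.4]{Wal88}.
\end{proof}

The next lemma allows us to descend from the top degree.

\begin{lemt}\label{Lem:efface}
Let $\pi$ be a Harish-Chandra module and let $i\geq1$. There is an exact sequence of Harish-Chandra modules $0\to\pi_2\to\pi_1\to\pi\to0$ for which the connecting map $T_i(\pi)\to T_{i-1}(\pi_2)$ is injective.
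\end{lemt}

\begin{proof}
Choose a surjection $P:=\bP(F)\to\pi$ with $F$ finite-dimensional. Let $I$ be the annihilator of $\pi$ in the noetherian algebra $\mathcal Z:=\RU(\g)^G$; it has finite codimension. Each $K$-isotypic part of $P$ is finitely generated over $\mathcal Z$ \cite[Section 3.4]{Wal88}. So $P/I^kP$ is a Harish-Chandra module for every $k\geq1$.

The complex $C_\bullet:=(E_\bullet\otimes P)^K$ consists of finitely generated $\mathcal Z$-modules. It is exact in positive degrees by \eqref{Eq:acyclic}, and $C_\bullet/I^kC_\bullet$ computes $T_*(P/I^kP)$. By the Artin--Rees lemma, for large $k$ we have
\[
\partial C_i\cap I^kC_{i-1}\subseteq\partial(IC_i).
\]
If $c\in C_i$ and $\partial c\in I^kC_{i-1}$, it follows that $c\in IC_i+\partial C_{i+1}$. Thus $T_i(P/I^kP)\to T_i(P/IP)$ is zero. The surjection $\pi_1:=P/I^kP\to\pi$ factors through $P/IP$, so it also induces zero on $T_i$. The lemma follows from the long exact sequence.
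\end{proof}

\subsection{Null cones}
Let $\CN\subseteq X$ be the common zero set of the quadratic forms by which $\p^+$ acts on $\omega=\BC[X]$.

\begin{lemt}\label{Lem:null}
We have $\max_\tau e(\tau)=\dim\p^+-\codim_X\CN=d(G,H)$.
\end{lemt}

\begin{proof}
The space $\oH_i(\p^+,\omega)=\bigoplus_\tau\tau\otimes\oH_i(\p^+,\omega_\tau)$ is the Koszul homology of $\dim\p^+$ quadratic forms defining $\CN$. Its top nonzero degree is $\dim\p^+$ minus the grade of the ideal that they generate. In a polynomial ring, grade equals codimension. See \cite[Theorem 1.6.17 and Corollary 2.1.4]{BH98} for these two facts, which give the first equality.

The number $\dim\p^+-\codim\CN$ is additive over the factors of $M'$. Each factor, together with the corresponding factor of $K_H'$, is one of the pairs
\[
(\Sp(2n,\BR),\RO(m)),\qquad(\RO^*(2n),\Sp(m)),\qquad(\RU(p,q),\RU(m)),
\]
where $m=0$ is allowed. We must show that the number is $\alpha(n,m)$, $\gamma(n,m)$ and $\beta(p,q,m)$, respectively.

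In the first two cases, put $(l,\epsilon)=(m,1)$ and $(l,\epsilon)=(2m,-1)$, respectively. Then $\dim\p^+=n(n+\epsilon)/2$. The cone $\CN$ consists of the $n$-tuples in $\BC^l$ whose span is isotropic for a nondegenerate $\epsilon$-symmetric form. The isotropic $k$-planes form a variety of dimension $k(l-k)-k(k+\epsilon)/2$. So the tuples of rank $k$ in $\CN$ have codimension
\[
c(k)=(n-k)(l-k)+k(k+\epsilon)/2,\qquad0\leq k\leq\min(n,\lfloor l/2\rfloor),
\]
in $X$. In this range,
\[
c(k)-c(k-1)=3k-n-l-1+(\epsilon-1)/2<0 .
\]
Hence the minimum occurs at $k=\min(n,\lfloor l/2\rfloor)$. With $t:=n-k$ we obtain
\[
\dim\p^+-\codim\CN=t(t+4k-2l+\epsilon)/2 .
\]
This is zero if $k=n$. Otherwise it is $t(t+\epsilon)/2$ for even $l$, and $t(t-1)/2$ for odd $l$. These are the values of $\alpha(n,m)$ and $\gamma(n,m)$.

In the third case, $\dim\p^+=pq$, and $\CN$ consists of the pairs of matrices $(x,y)$ of sizes $p\times m$ and $m\times q$ with $xy=0$. The part where $y$ has rank $k$ has codimension $(m-k)(q-k)+pk$ in $X$. Therefore
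\[
\dim\p^+-\codim\CN=\max_{0\leq k\leq\min(q,m)}(q-k)(p-m+k).
\]
We may assume $p\geq q$. The maximum is taken at an allowed integer nearest to $(m+q-p)/2$, and it equals $\beta(p,q,m)$.
\end{proof}

\subsection{Proof of Theorem \ref{ThmB}}
Write $d:=d(G,H)$. By Theorem \ref{ThmA} and Lemma \ref{Lem:CW}, it is enough to prove the assertions for the functors
\[
\oH_i(\g,K;\omega\otimes-)=\bigoplus_\tau\tau\otimes\oH_i(\g,K;\omega_\tau\otimes-)
\]
on Harish-Chandra modules. By Lemmas \ref{Lem:res} and \ref{Lem:null}, they vanish for $i>d$. In particular, the functor in degree zero is exact when $d=0$.

Now choose $\tau$ with $e(\tau)=d$. By Lemma \ref{Lem:top}, the corresponding functor $T_d$ is nonzero on some Harish-Chandra module. By Lemma \ref{Lem:efface} and descending induction, so is $T_i$ for each $0\leq i\leq d$. The long exact sequence shows that $T_i$ is then nonzero on some composition factor of that module.

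Finally, let $d\geq1$, and take $\pi$ with $T_1(\pi)\neq0$. Lemma \ref{Lem:efface} gives an inclusion $\pi_2\subseteq\pi_1$ for which $T_0(\pi_2)\to T_0(\pi_1)$ is not injective. So the functor in degree zero is not exact. \qed

\end{document}
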